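# Isomorphic rigidity of noncommutative $L_p$-spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M,N$ be II$_1$ factors with separable preduals and let $1\le p<\infty$, $p\ne2$. We prove that if the Banach space $L_p(M)$ embeds isomorphically into $L_p(N)$, then $M$ or its opposite algebra embeds into an amplification of $N$. No complete boundedness, positivity or complementation is assumed. This classifies the spaces $L_p(M)$ up to isomorphism for factors with nontrivial fundamental group. It also shows that hyperfiniteness and Connes embeddability are isomorphic invariants of $L_p(M)$, and that no separable noncommutative $L_p$-space contains all the others.

## 1. Introduction

We write $X\hookrightarrow Y$ for an isomorphic embedding of complex Banach spaces, $\mathcal R$ for the hyperfinite II$_1$ factor, and $S_p$ for the Schatten class.

Every separable commutative $L_p$-space embeds into $L_p(0,1)$. Junge, Sukochev and Zanin [JSZ] take $L_p(\mathcal R)$ as the noncommutative counterpart of $L_p(0,1)$ and ask which operator ideals embed into it. Behind this lie two more basic questions. Which noncommutative $L_q$-spaces embed into $L_p(\mathcal R)$? How much of $M$ does the Banach space $L_p(M)$ remember?

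### Previous results

* **Embeddings.** Junge [J] embedded $S_q$ into $L_p(\mathcal R)$ for $1\le p<q<2$. This was extended in [JSZ] to every separable ideal other than $S_p$ whose sequence space embeds into $L_p(0,1)$. Gao and Huang [GH] recently answered in the negative the converse question posed in [JSZ].
* **Types and hyperfinite algebras.** Haagerup, Rosenthal and Sukochev [HRS] separated finite from infinite algebras and classified the separable $L_p$-spaces of hyperfinite semifinite algebras. Huang and Sukochev [HS] separated type III from semifinite algebras. Gao, Huang and Zhu [GHZ] found continuum many isomorphism classes among hyperfinite type III algebras.
* **Non-hyperfinite II$_1$ factors.** Here the known results show a loss of information. The spaces $L_p(L(\mathbb F_n))$, $n\ge2$, are all isomorphic [HRS], and $L(\mathbb F_2)$ is isomorphic to $\mathcal R$ as a Banach space [Pi].
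* **Isometries.** Isometric embeddings come from Jordan homomorphisms [Y]. A II$_1$ factor with separable predual embeds into $\mathcal R^\omega$ if and only if its predual is almost isometrically finitely representable in $S_1$ [K].

I know of no earlier result that distinguishes the $L_p$-spaces of two II$_1$ factors with separable preduals up to isomorphism.

### New results

For a von Neumann algebra $N$, let $(\widehat N,\tau)$ be $N$ with a normal faithful semifinite trace if $N$ is semifinite. Otherwise let it be the continuous core of $N$ with its canonical trace.

Write $M\prec N$ if there is a nonzero normal $*$-homomorphism $\pi:M\to\widehat N\bar\otimes B(\ell_2)$ such that $\pi(1)$ has finite trace. For II$_1$ factors this says that $M$ embeds unitally into some amplification $N^t$. Write $M\prec_\pm N$ if $M\prec N$ or $M^{op}\prec N$. The opposite algebra has to appear, since $L_p(M^{op})$ is isometric to $L_p(M)$.

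**Theorem A.** *Let $M$ be a von Neumann algebra of type II$_1$ with separable predual, and let $N$ be any von Neumann algebra. Suppose that $1\le p,q<2$, or that $2<p=q<\infty$. If $L_q(M)\hookrightarrow L_p(N)$, then $M\prec_\pm N$.*

**Theorem B.** *Let $M,N$ be II$_1$ factors with separable preduals, and let $1\le p<\infty$, $p\neq2$. The following are equivalent.*

1. *$L_p(M)\hookrightarrow L_p(N\bar\otimes B(\ell_2))$.*
2. *For some $k$, $L_p(M)$ is isometric to a $1$-complemented subspace of $L_p(M_k(N))$.*
3. *$M\prec_\pm N$.*

*If $M$ or $N$ has nontrivial fundamental group, these are also equivalent to $L_p(M)\hookrightarrow L_p(N)$, and*
$$L_p(M)\simeq L_p(N)\iff M\prec_\pm N\ \text{ and }\ N\prec_\pm M .$$

**Corollary C.** *Let $1\le p<\infty$, $p\ne2$. All algebras denoted $M$ or $N$ below have separable preduals.*

1. *If $M$ is semifinite, $N$ is injective and $L_p(M)\hookrightarrow L_p(N)$, then $M$ is injective.*
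2. *Let $M$ be a II$_1$ factor, and let $q=p$ or $p<q<2$. Then $L_q(M)\hookrightarrow L_p(\mathcal R)$ if and only if $M\cong\mathcal R$. In particular, $L_p(L(\mathbb F_2))\not\hookrightarrow L_p(\mathcal R)$.*
3. *A II$_1$ factor $M$ embeds into $\mathcal R^\omega$ if and only if the finite-dimensional subspaces of $L_p(M)$ embed into $S_p$ with uniformly bounded distortion. By [JNVWY], this fails for some $M$.*
4. *There are continuum many II$_1$ factors $M$ such that none of the spaces $L_p(M)$ embeds into another.*
5. *There is no $N$ such that $L_p(M)\hookrightarrow L_p(N)$ for every II$_1$ factor $M$.*
6. *There is a non-hyperfinite II$_1$ factor $M$ such that every II$_1$ factor $N$ with $L_p(N)\simeq L_p(M)$ is an amplification of $M$.*

We do not treat type III source algebras or exponents below $1$. We also do not give a sufficient condition for isomorphism when both fundamental groups are trivial.

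### Method

Given an embedding $T$, we consider weighted matrices $[T(uxv)]_{u,v}$ indexed by unitaries of $M$. Khintchine inequalities, iterated as in [HP], show that these matrices and their transposes cannot all be small (§4). An inverse theorem then produces a homomorphism (§3).

The inverse theorem is modelled on those of Gowers–Hatami [GoH] and De Chiffre–Ozawa–Thom [DOT], which need an invariant mean. In general no such mean is available on the unitary group $U(M)$. We use a random walk instead, in the spirit of noncommutative Poisson boundaries [DP]. A stationarity argument gives a "dark subspace" of the kind studied by Maassen and Kümmerer [MK]. Linearity, through a theorem of Goldstein, turns this into a $*$-representation. The final convexity step follows Popa's intertwining technique [Po].

## 2. Tools

### Notation

For a semifinite algebra with trace $\tau$, let $\mu_t(x)$ be the generalized singular values of a $\tau$-measurable operator $x$. Let $\operatorname{rk}x$ be the trace of its left (equivalently, right) support. Matrix amplifications carry the unnormalized trace. We use the following facts [FK]:
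$$\mu_{s+t}(x+y)\le\mu_s(x)+\mu_t(y),\qquad \mu_{s+t}(xy)\le\mu_s(x)\mu_t(y),\qquad |\tau(xy)|\le\int_0^\infty\mu_t(x)\mu_t(y)\,dt .$$
For a projection $f$ we have $\operatorname{rk}(x-fxf)\le2\tau(1-f)$, and hence
$$\mu_t(fxf)\ge\mu_{t+2\tau(1-f)}(x).\tag{1}$$

We take $L_p(N)$ to be the tracial space if $N$ is semifinite, and the Haagerup space otherwise; see [PX]. In both cases its elements are $\tau$-measurable operators affiliated with $\widehat N$, and $\mu_t(x)\le t^{-1/p}\|x\|_p$. Equality holds in the Haagerup case. The Haagerup constructions for $N\bar\otimes B(\ell_2)$ and $N^{op}$ take place over $\widehat N\bar\otimes B(\ell_2)$ and $\widehat N^{op}$.

We use Douglas factorization: if $h\in L_r(N)_+$, $a\in L_r(N)$ and $aa^*\le Ch^2$, then $a=hw$ for a unique $w\in\operatorname{supp}(h)N$.

### Three known theorems

The symbols $\varepsilon_k,\varepsilon'_l,\varepsilon_{kl}$ denote independent random signs. Random operators are regarded as affiliated with the tensor product of the given algebra with $L_\infty$ of the probability space. For a finite family $y=(y_k)$ put
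$$\mathsf S_p(y)=\max\Big\{\big\|(\textstyle\sum y_k^*y_k)^{1/2}\big\|_p,\ \big\|(\sum y_ky_k^*)^{1/2}\big\|_p\Big\}.$$

**(K) Khintchine inequality** [LP1, JX]. For $2\le p<\infty$ and $y_k\in L_p(N)$,
$$\mathsf S_p(y)\le\Big\|\sum\varepsilon_ky_k\Big\|_p\le B_p\,\mathsf S_p(y).$$

**(G) Little Grothendieck inequality.** Let $1\le p<2$ and $1/\kappa=1/p-1/2$. Let $T$ be a bounded operator from a Hilbert space to $L_p(N)$. There is $d\in L_\kappa(N)_+$ with
$$\|T^*z\|^2\le\|zd\|_2^2+\|dz\|_2^2\qquad(z\in L_{p'}(N)).$$
For $p=1$ this is due to Haagerup [H]. For $p>1$ it follows from (K) for $p'$ by the usual separation argument; see [LP2]. Applying Hahn–Banach to the functional $(zd,dz)\mapsto\langle z,Tx\rangle$, we can write every $Tx$ as
$$Tx=da+bd,\qquad \|a\|_2,\|b\|_2\le\|x\|.\tag{2}$$

**(O) Goldstein's theorem** [G, HL]. Let $V$ be a bounded bilinear form on a C$^*$-algebra. Suppose $V(a,b)=0$ whenever $a,b$ are self-adjoint and $ab=0$. Then $V(x,y)=\varphi(xy)+\psi(yx)$ for some bounded functionals $\varphi,\psi$.

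### Generalized limits

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. Let $(x_m)$ be a bounded sequence in $L_s(A)$, where $1\le s<\infty$ and $A$ is semifinite if $s=1$.

For $s>1$, let $\operatorname{LIM}x_m$ be the weak limit of the Cesàro means along $\mathcal U$. For $s=1$, take their weak$^*$ limit in $A^*$, and let $\operatorname{LIM}x_m\in L_1(A)$ be its normal part [T, III.2].

The operation LIM is linear, positive, contractive and shift invariant. It commutes with left and right multiplication by $A$, with passage to corners, and with isomorphisms. In particular, it is computed entrywise on finite matrices.

**Lemma 1.** *Some sequence of finite convex combinations of the $x_m$ converges to $\operatorname{LIM}x_m$, in norm if $s>1$ and in measure if $s=1$.*

For $s=1$ this is a noncommutative form of the Bukhvalov–Lozanovskii theorem.

*Proof.* For $s>1$, use Mazur's theorem. Let $s=1$. After subtracting the limit, we may assume that the Cesàro means $z_m$ converge weak$^*$ along $\mathcal U$ to a singular functional $\varphi$. Write $\varphi$ as a linear combination of four positive singular functionals, and let $\psi$ be their sum.

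Fix $\eta>0$. Let $\lambda$ be the supremum of $\psi$ on projections of finite trace, and choose such projections $f_k$ with $\psi(f_k)\to\lambda$. By singularity, $f_k$ is an orthogonal sum of $\psi$-null projections [T, III.3.8]. Removing finitely many of these, we may assume $\tau(f_k)\le2^{-k}\eta$.

Put $e=1-\bigvee_k f_k$. Then $\tau(1-e)\le\eta$ and $\psi(1-e)=\lambda$, so $\psi$ vanishes on all finite-trace subprojections of $e$. Hence $\varphi(eye)=0$ for $y\in A$ with $\operatorname{rk}y<\infty$. By norm approximation, the same holds for all $y\in A\cap L_2(A)=(L_1+L_2)^*$.

Thus $ez_me\to0$ weakly in $L_1+L_2$ along $\mathcal U$. Mazur's theorem gives a convex combination $z$ with $\mu_\eta(eze)\le\eta$. By (1), $\mu_{3\eta}(z)\le\eta$. ∎

## 3. The inverse theorem

Let $M$ be a von Neumann algebra with separable predual and a faithful normal tracial state. Let $2\le r<\infty$, and let $N$ be a von Neumann algebra, semifinite if $r=2$.

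Call a matrix $Y$ over $L_r(N)$ *$\eta$-small* if $\|Y\|_r\le\eta$ when $r>2$, and if $\mu_\eta(Y)\le\eta$ when $r=2$.

**Theorem 2.** *Suppose $M\not\prec N$, and let $\phi:L_r(M)\to L_r(N)$ be bounded and linear. For every finite $F\subset M$ and $\eta>0$, there are finitely supported probability measures $\alpha,\beta$ on $U(M)$ such that all the matrices*
$$A_{\alpha,\beta}(x)=\Big[\sqrt{\alpha(u)\beta(v)}\;\phi(uxv)\Big]_{u,v},\qquad x\in F,$$
*are $\eta$-small.*

*Proof.* Assume $\|\phi\|\le1$ and put $s=r/2$. Choose a countable subgroup $G=\{g_1,g_2,\dots\}$ of $U(M)$ that is $\|\cdot\|_r$-dense and whose linear span $\mathcal A\subset M$ contains $F$. Fix a probability measure $\nu$ on $G$ giving positive mass to every point.

**Step 1: a representation of $\mathcal A$.** Define
$$K(x,y)=\operatorname{LIM}_m\sum_{v\in G}\nu^{*m}(v)\,\phi(xv)\phi(yv)^*\in L_s(N),\qquad x,y\in\mathcal A .$$
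This kernel is sesquilinear and positive definite, with $\|K(x,y)\|_s\le\|x\|_r\|y\|_r$. Shift invariance gives
$$\sum_b\nu(b)K(xb,yb)=K(x,y).\tag{3}$$

Let $\widetilde N=N\bar\otimes B(\ell_2)$, with matrix units $E_{ij}$. Put
$$H=[2^{-i-j}K(g_i,g_j)]_{i,j}\in L_s(\widetilde N)_+,\qquad P=\operatorname{supp}H,\qquad \Phi(g_i)=2^iE_{1i}H^{1/2}.$$
Then $\Phi(x)\Phi(y)^*=K(x,y)\otimes E_{11}$ for $x,y\in G$. Since $K$ is sesquilinear, $\Phi$ extends linearly to $\mathcal A$ and satisfies the same identity there.

For $b\in G$ let $D_b=\sum_i2^{-i}E_{i1}\Phi(g_ib)$. Then $D_b=D_bP$, and (3) gives $\sum_b\nu(b)D_bD_b^*=H$. Douglas factorization yields $W_b\in P\widetilde NP$ with $D_b=H^{1/2}W_b$. Equivalently, $\Phi(gb)=\Phi(g)W_b$ for all $g\in G$.

An element $w\in P\widetilde NP$ with $\Phi(G)w=0$ is zero. Hence $W$ extends to a unital algebra homomorphism $\mathcal A\to P\widetilde NP$, and
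$$\Phi(xy)=\Phi(x)W_y,\qquad \sum_b\nu(b)W_bW_b^*=P\quad\text{(strongly)}.\tag{4}$$
For the second identity, note that the partial sums $\Sigma_k$ satisfy $H^{1/2}\Sigma_kH^{1/2}\uparrow H$. The homomorphism $W$ need not be bounded or preserve adjoints.

**Step 2: a convex set.** Put $\rho_g=\Phi(g)^*\Phi(g)$. Let $\mathcal C$ be the closure of $\operatorname{conv}\{\rho_g:g\in G\}$, taken in norm if $r>2$ and in measure if $r=2$. Since $W_b^*\rho_gW_b=\rho_{gb}$, the set $\mathcal C$ is invariant under $\rho\mapsto W_b^*\rho W_b$.

We have $\|W_x^*\rho_gW_x\|_s=\|K(gx,gx)\|_s\le\|x\|_r^2$. By convexity, and Fatou's lemma when $r=2$, the set $\mathcal C$ lies in the unit ball of $L_s(P\widetilde NP)_+$ and
$$\|\rho^{1/2}W_x\|_r\le\|x\|_r\qquad(\rho\in\mathcal C,\ x\in\mathcal A).\tag{5}$$

We claim that the theorem follows if $0\in\mathcal C$. For $\rho=\sum_u\alpha(u)\rho_u$, we have $W_x^*\rho W_x=C_x^*C_x$, where $C_x$ is the column with entries $\sqrt{\alpha(u)}\,\Phi(ux)$. So $W_x^*\rho W_x$ has the same singular values as
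$$C_xC_x^*=\big[\sqrt{\alpha(u)\alpha(u')}\,K(ux,u'x)\big]_{u,u'}
=\operatorname{LIM}_m\sum_v\nu^{*m}(v)\big[\sqrt{\alpha(u)\alpha(u')}\,\phi(uxv)\phi(u'xv)^*\big]_{u,u'}.$$
Each $W_x$ is a bounded operator. So if $0\in\mathcal C$, we can choose $\alpha$ making these matrices arbitrarily close to $0$ for all $x\in F$.

Now apply Lemma 1 to their direct sum over $F$, and approximate the resulting convex combination of the $\nu^{*m}$ by a finitely supported $\beta$. This makes every $A_{\alpha,\beta}(x)A_{\alpha,\beta}(x)^*$ arbitrarily close to $0$, proving the claim.

From now on assume $0\notin\mathcal C$. We shall prove that $M\prec N$.

**Step 3: a stationarity argument.** We show that there is $\rho\in\mathcal C$ with
$$\rho^{1/2}W_bW_b^*\rho^{1/2}=\rho\qquad\text{for all }b\in G.\tag{6}$$

On $L_s(\widetilde N)_+$ define
$$\Psi(\rho)=\|\rho\|_s^s\quad(s>1),\qquad\qquad\Psi(\rho)=\tau\big((1+\rho)^{-1}-1\big)\quad(s=1).$$
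This function is norm continuous and bounded on bounded sets, and $\Psi(a^*a)=\Psi(aa^*)$. It is also strictly convex. For $s>1$ this follows from strict convexity of $L_s$. For $s=1$ it follows from the identity
$$\tfrac12(a+b)-\big(\tfrac12(a^{-1}+b^{-1})\big)^{-1}=\tfrac12(a-b)(a+b)^{-1}(a-b),$$
applied to $a=(1+\rho)^{-1}$ and $b=(1+\rho')^{-1}$.

For $\rho\in\mathcal C$, (4) gives $\rho=\sum_b\nu(b)\rho^{1/2}W_bW_b^*\rho^{1/2}$, and the series converges absolutely by (5). Jensen's inequality gives
$$\Psi(\rho)\le\sum_b\nu(b)\Psi(W_b^*\rho W_b),\tag{7}$$
with equality only if (6) holds.

Let $\Omega=(G,\nu)^{\mathbb N}$ and $\sigma_m(\omega)=\rho_{\omega_m\cdots\omega_1}$. Put $\sigma=\operatorname{LIM}\sigma_m$, computed in
$$L_s(L_\infty(\Omega)\bar\otimes\widetilde N)=L_s(\Omega;L_s(\widetilde N)).$$
By Lemma 1, after passing to an almost everywhere convergent subsequence, $\sigma(\omega)\in\mathcal C$ almost surely.

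Write $(b,\omega)=(b,\omega_1,\omega_2,\dots)$. Then $\sigma_{m+1}(b,\omega)=W_b^*\sigma_m(\omega)W_b$, so $\sigma(b,\omega)=W_b^*\sigma(\omega)W_b$ almost surely. Therefore
$$\int\Psi(\sigma(\omega))\,d\omega=\int\sum_b\nu(b)\Psi(W_b^*\sigma(\omega)W_b)\,d\omega .$$
Thus equality holds in (7) for almost every $\rho=\sigma(\omega)$. Fix one such $\rho$.

**Step 4: linearity gives invariance.** By (5), the map $\theta(x)=\rho^{1/2}W_x$ extends to a contraction on $L_r(M)$. By (6) and density of $G$, we have $\theta(u)\theta(u)^*=\rho$ for every $u\in U(M)$.

For $\ell\in L_s(\widetilde N)^*$ define
$$V(x,y)=\ell\big(\theta(x)\theta(y^*)^*\big),\qquad x,y\in M.$$
This bilinear form is $\|\cdot\|_r$-continuous, hence separately normal.

Let $e,f\in M$ be orthogonal projections, and put $u=ze+z'f+(1-e-f)$ with $z,z'\in\mathbb T$. The function $V(u,u^*)$ is constant, and its coefficient of $z\overline{z'}$ is $V(e,f)$. Thus $V(e,f)=0$. By the spectral theorem and (O),
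$$V(x,y)=\varphi(xy)+\psi(yx).$$
Taking normal parts in the variable $x$, we may assume that $\varphi$ and $\psi$ are normal.

By (4) and continuity, $\sum_b\nu(b)V(xb,b^*)=V(x,1)$ for $x\in M$. This says that $\psi\circ\Lambda=\psi$, where $\Lambda(x)=\sum_b\nu(b)b^*xb$.

By strict convexity of $L_2(M)$, the fixed vectors of $\Lambda$ commute with $G$, so they are exactly the central vectors. By the mean ergodic theorem, the Cesàro means of $\Lambda^k(x)$ converge in $L_2$, and hence ultraweakly, to the centre-valued trace of $x$. So $\psi$ is tracial, and $V(x,y)$ depends only on $xy$. Since $\ell$ was arbitrary,
$$\theta(xb)\theta(yb)^*=\theta(x)\theta(y)^*\qquad(x,y\in\mathcal A,\ b\in G).\tag{8}$$

**Step 5: the homomorphism.** Let $Q\le P$ be the supremum of the right supports of the $\theta(g)$, $g\in G$. From $\theta(g)W_b=\theta(gb)$ we get $QW_b=QW_bQ$. From (8) we get $QW_bW_b^*Q=Q$.

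Hence $\pi(x)=QW_x$ is a unital homomorphism $\mathcal A\to Q\widetilde NQ$, and each $\pi(b)$, $b\in G$, is an invertible coisometry. So each $\pi(b)$ is unitary and $\pi$ is a $*$-homomorphism.

Since $\rho=Q\rho Q$, we have $\pi(g)^*\rho\pi(g)=W_g^*\rho W_g\in\mathcal C$. By Lemma 1,
$$h=\operatorname{LIM}_m\sum_g\nu^{*m}(g)\pi(g)^*\rho\pi(g)$$
belongs to $\mathcal C$. In particular $h\ne0$. Also $h=QhQ$ and $h=\sum_b\nu(b)\pi(b)^*h\pi(b)$. All the operators $\pi(b)^*h\pi(b)$ have the same value of $\Psi$ as $h$, so strict convexity forces $h$ to commute with $\pi(G)$.

Choose $\lambda>0$ such that $e=1_{(\lambda,\infty)}(h)\neq0$. This is a finite-trace projection in $\widehat N\bar\otimes B(\ell_2)$ that commutes with $\pi(\mathcal A)$. The $*$-homomorphism
$$\pi_0(x)=e\pi(x)=(eh^{-1/2})\,h^{1/2}W_x$$
satisfies $\mu_t(\pi_0(x))\le\lambda^{-1/2}t^{-1/r}\|x\|_r$, by (5). Integrating over $0<t<\tau(e)$ gives $|\tau(\pi_0(x))|\le C\|x\|_r$.

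So $\tau\circ\pi_0$ extends to a normal trace $\tau'$ on $M$. The map $\pi_0$ induces a unitary from $L_2(M,\tau')$ onto the $L_2$-space of the von Neumann algebra generated by $\pi_0(\mathcal A)$, and this unitary intertwines the left actions of $\mathcal A$. Hence $\pi_0$ extends to a normal $*$-homomorphism on $M$ with $\pi_0(1)=e$. Thus $M\prec N$, a contradiction. ∎

## 4. Proof of Theorem A

Fix a faithful normal tracial state on $M$. Suppose that $M\not\prec_\pm N$, and that $T:L_q(M)\to L_p(N)$ is bounded with $\|Tx\|_p\ge\|x\|_q$.

### 4.1 Test arrays

Since $M$ is of type II$_1$, it contains a unital system of matrix units $(e_{ij})_{i,j\le n}$ for every $n$. Given finitely supported probability measures $\alpha,\beta$ on $U(M)$, put
$$x_{kl}=\sqrt{\alpha(u)\beta(v)/n}\;ue_{ij}v,\qquad k=(u,i),\quad l=(v,j),$$
and $Z=\sum_{k,l}\varepsilon_k\varepsilon'_lx_{kl}$. Then
$$\sum x_{kl}^*x_{kl}=\sum x_{kl}x_{kl}^*=1,\qquad \|Z\|_2=1,\qquad \operatorname{rk}Z(\varepsilon,\varepsilon')\le1/n.\tag{9}$$
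The last assertion holds because $e_{ij}=e_{i1}e_{11}e_{1j}$, so every value of $Z$ has the form $ae_{11}b$.

**Lemma 3.** *Let $\phi:L_r(M)\to L_r(N)$ be bounded with $r>2$, or let $r=2$ and $\phi:L_2(M)\to L_2(\widehat N,\tau)$ be bounded. For all $n$ and $\eta>0$ there are $\alpha,\beta$ such that the matrix $[\phi(x_{kl})]_{k,l}$ and its transpose are both $\eta$-small.*

*Proof.* When $r=2$, replace $N$ by $\widehat N$; this does not change the relation $\prec$. Our assumption says that $M\not\prec N\oplus N^{op}$. Apply Theorem 2 to the map $x\mapsto\phi(x)\oplus\phi(x)^{op}$, with $F=\{e_{ij}\}$ and $\eta/n^2$ in place of $\eta$.

A matrix $[a_{kl}^{op}]$ has the same singular values as the transpose of $[a_{kl}]$. The matrix $[\phi(x_{kl})]$ consists of the $n^2$ blocks $n^{-1/2}A_{\alpha,\beta}(e_{ij})$. Summing over these blocks proves the lemma. ∎

### 4.2 The case $p=q>2$

Let $Y=[y_{kl}]$ be a matrix over $L_p(N)$, with transpose $Y^{\mathsf t}$. Apply (K) first in $\varepsilon'$, and then in $\varepsilon$ to the resulting row and column. This gives
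$$\Big\|\sum\varepsilon_k\varepsilon_l'y_{kl}\Big\|_p\le B_p^2\max\{\mathsf S_p(y),\|Y\|_p,\|Y^{\mathsf t}\|_p\}.\tag{10}$$

Take $y_{kl}=Tx_{kl}$, with $\alpha,\beta$ given by Lemma 3 for $r=p$ and $\eta=1$. By (K) and (9),
$$\mathsf S_p(y)\le\Big\|\sum\varepsilon_{kl}Tx_{kl}\Big\|_p\le B_p\|T\|.$$
Hölder's inequality and (9) give $\|Z\|_p\ge n^{1/2-1/p}$. Hence (10) yields
$$n^{1/2-1/p}\le B_p^2\max\{B_p\|T\|,1\}$$
for every $n$, which is false.

### 4.3 The case $p,q<2$

We first compress $T$ to an operator on $L_2$.

**Lemma 4.** *There are $\delta>0$ and a bounded linear map $\phi:L_2(M)\to L_2(\widehat N,\tau)$ such that*
$$\mu_\delta(\phi(u))\ge\delta\quad(u\in U(M)),\qquad \mu_t(\phi(x))\le\|T\|\,t^{-1/p}\|x\|_q\quad(x\in L_2(M),\ t>0).\tag{11}$$

*Proof.* Apply (2) to the restriction of $T$ to $L_2(M)$. We first find $\delta$ such that $\mu_{5\delta}(Tu)\ge\delta$ for all unitaries $u$.

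In the Haagerup case this follows from $\mu_t(Tu)\ge t^{-1/p}$. In the tracial case, (2) gives $\mu_{4t}(Tu)\le\mu_t(d)(\mu_t(a)+\mu_t(b))$. By Hölder's inequality,
$$\int_I\mu_{4t}(Tu)^p\,dt\le\big(2\|\mu(d)1_I\|_\kappa\big)^p .$$
Choose $t_0$ such that the right side is at most $1/8$ for $I=(0,t_0)\cup(1/t_0,\infty)$. The integral over $(0,\infty)$ is at least $1/4$. Hence $\mu_{4t_0}(Tu)^p\ge t_0/8$ for all $u$, and the required $\delta$ exists.

Now choose $f=1_{[0,\lambda]}(d)\in\widehat N$ with $\tau(1-f)\le\delta$, and put $T_1x=f(Tx)f$. In the tracial case, (2) gives $\|T_1x\|_2\le2\lambda\|x\|_2$, and we take $\phi=T_1$.

In the Haagerup case, (2) and the boundedness of $T$ give
$$\mu_t(T_1x)\le C\min(t^{-1/2},t^{-1/p})\|x\|_2 .$$
So $T_1$ maps $L_2(M)$ boundedly into the tracial space $L_{p_1}(\widehat N,\tau)$ for $p<p_1<2$. Apply (2) to this map and compress once more in the same way. We obtain a projection $f'$ with $\tau(1-f')\le\delta$ such that $\phi(x)=f'(T_1x)f'$ is bounded into $L_2(\widehat N,\tau)$.

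In both cases the first inequality in (11) follows from (1). The second holds because compression does not increase singular values. ∎

Next we need a version of (10) that ignores operators of small rank. Over a semifinite algebra, put
$$\|x\|_{4,t}=\inf\{\|x-x_0\|_4:\operatorname{rk}x_0\le t\}.$$
Note that $\int_t^\infty\mu_s(x)^4\,ds\le\|x\|_{4,t}^4$.

**Lemma 5.** *For every finite matrix $Y=[y_{kl}]$ of measurable operators,*
$$\Big\|\sum\varepsilon_k\varepsilon'_ly_{kl}\Big\|_{4,4t}\le B_4^2\max\{\mathsf S_4(y),\|Y\|_{4,t},\|Y^{\mathsf t}\|_{4,t}\}.$$

*Proof.* Consider first a singly indexed family $(y_k)$, with column $\mathrm{Col}=\sum y_k\otimes E_{k1}$ and row $\mathrm{Row}=\sum y_k\otimes E_{1k}$.

If $\operatorname{rk}x_0\le t$, the right support of $x_0E_{11}$ has the form $(1-f)\otimes E_{11}$ with $\tau(1-f)\le t$. Then $\|\mathrm{Col}\cdot f\|_4\le\|\mathrm{Col}-x_0\|_4$. In the same way, a perturbation of $\mathrm{Row}$ gives a projection $f'$ acting on the left.

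The sums $\sum\varepsilon_ky_k$ and $\sum\varepsilon_kf'y_kf$ differ by an operator of rank at most $2t$. Applying (K) to the second sum gives
$$\Big\|\sum\varepsilon_ky_k\Big\|_{4,2t}\le B_4\max\{\|\mathrm{Col}\|_{4,t},\|\mathrm{Row}\|_{4,t}\}.$$
Use this first in $\varepsilon'$, with $2t$ in place of $t$, and then in $\varepsilon$, exactly as for (10). ∎

We now finish the proof. All norms below are tracial. The constants $c,C>0$ may depend on $p,T,\phi,\delta$, but not on $n,\eta,\alpha,\beta$ or the parameter $\gamma$ introduced at the end.

Fix $n$ and $0<\eta<1$, and choose $\alpha,\beta$ by Lemma 3 for the map $\phi$ of Lemma 4. By (9), the operator
$$S=\sum_{k,l}\big(\phi(x_{kl})^*\phi(x_{kl})+\phi(x_{kl})\phi(x_{kl})^*\big)$$
satisfies $\tau(S)\le2\|\phi\|^2$. Let $f$ be its spectral projection for $[0,8\|\phi\|^2/\delta]$, so that $\tau(1-f)\le\delta/4$. Put
$$y_{kl}=f\phi(x_{kl})f,\qquad Y=[y_{kl}],\qquad X=\sum\varepsilon_k\varepsilon'_ly_{kl}=f\phi(Z)f.$$

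**Upper bounds for $X$.** We have $\mathsf S_4(y)^2\le\|fSf\|_2\le C$, $\|Y\|_2\le\|\phi\|$ and $\mu_\eta(Y)\le1$. Removing the part of $Y$ on which $|Y|>1$ therefore gives $\|Y\|_{4,\eta}\le C$. The same holds for $Y^{\mathsf t}$. By orthogonality and Lemma 5,
$$\|X\|_2\le C,\qquad \|X\|_{4,4\eta}\le C.\tag{12}$$

By (9), each value of $Z$ satisfies $\|Z(\varepsilon,\varepsilon')\|_q\le n^{1/2-1/q}\|Z(\varepsilon,\varepsilon')\|_2$. So (11) gives
$$\mathbb E\,\tau\big(1_{(\lambda,\infty)}(|X|)\big)\le C\lambda^{-p}n^{p(1/2-1/q)}\qquad(\lambda>0).$$
Equivalently,
$$\mu_t(X)\le Cn^{1/2-1/q}\,t^{-1/p}.\tag{13}$$

**An operator correlated with $X$.** Let $\mathcal W$ be an orthonormal basis of $\operatorname{span}\{e_{ij}\}$ consisting of $n^2$ unitaries, for instance the Weyl basis.

For unitaries $u,v$ and $w\in\mathcal W$, consider $a=f\phi(uwv)f$. By (1) and (11), $\mu_{\delta/2}(a)\ge\delta$. So the projection $e=1_{(\delta/2,\infty)}(|a|)$ satisfies $\delta/2\le\tau(e)<\infty$. With $a=\operatorname{sgn}(a)|a|$ the polar decomposition, set
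$$\zeta_{uv}(w)=\tau(e)^{-1/2}\operatorname{sgn}(a)\,e .$$
Then
$$\|\zeta_{uv}(w)\|_2=1,\qquad\|\zeta_{uv}(w)\|_4\le C,\qquad\tau\big(\zeta_{uv}(w)^*f\phi(uwv)f\big)\ge c .$$

Extend $\zeta_{uv}$ linearly to $\operatorname{span}\{e_{ij}\}$, and put
$$z_{kl}=\sqrt{\alpha(u)\beta(v)/n}\;\zeta_{uv}(e_{ij}),\qquad X'=\sum\varepsilon_k\varepsilon'_lz_{kl}.$$
Changing from the orthonormal basis $(\sqrt n\,e_{ij})$ to $\mathcal W$ gives $\|X'\|_2=1$ and
$$\mathbb E\,\tau(X'^*X)=\sum_{u,v}\frac{\alpha(u)\beta(v)}{n^2}\sum_{w\in\mathcal W}\tau\big(\zeta_{uv}(w)^*f\phi(uwv)f\big)\ge c .\tag{14}$$

The coefficients of $e_{ij}$ in the basis $\mathcal W$ have modulus at most $1/n$, so $\|\zeta_{uv}(e_{ij})\|_4\le Cn$. Two applications of (K), with the triangle inequality in $L_2$, give
$$\|X'\|_4\le B_4^2\Big(\sum\|z_{kl}\|_4^2\Big)^{1/2}\le Cn^{3/2}.\tag{15}$$

**The contradiction.** Let $\gamma>4\eta$. Split the integral $\int_0^\infty\mu_t(X)\mu_t(X')\,dt$ at $4\eta$ and $\gamma$, and apply Hölder's inequality on each piece. By (12)–(15),
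$$\begin{aligned}
c&\le\|X\|_2\,(4\eta)^{1/4}\|X'\|_4+\gamma^{1/4}\|X\|_{4,4\eta}+\Big(\int_\gamma^\infty\mu_t(X)^2\,dt\Big)^{1/2}\\
&\le C\big(n^{3/2}\eta^{1/4}+\gamma^{1/4}+n^{1/2-1/q}\gamma^{1/2-1/p}\big).
\end{aligned}$$
Choose first $\gamma$ small, then $n$ large, and then $\eta$ small. Since $q<2$, the right side becomes less than $c$. This proves Theorem A. ∎

## 5. Consequences

**Proof of Theorem B.** Theorem A gives (1)⇒(3), and (2)⇒(1) is clear. Under (3), $M$ or $M^{op}$ is a subfactor of a corner of some $M_k(N)$. Compression to that corner, followed by the trace-preserving conditional expectation, gives (2).

Suppose that one of the two factors has nontrivial fundamental group. That group contains arbitrarily large and arbitrarily small numbers. So an embedding of $M$ or $M^{op}$ into $N^t$ can be replaced by one into a corner of $N$, and (2) holds with $k=1$.

If also $N\prec_\pm M$, each of the two $L_p$-spaces is therefore complemented in the other. By symmetry, assume that $M$ has nontrivial fundamental group, and put $E=L_p(M)$. There are infinitely many orthogonal projections $e_k\in M$ with $e_kMe_k\cong M$. Thus $\ell_p(E)$ is complemented in $E$, which implies $E\simeq\ell_p(E)$. Pełczyński's decomposition method now gives $L_p(M)\simeq L_p(N)$. The converse follows from Theorem A. ∎

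**Proof of Corollary C.**

(1) The argument works for all pairs $p,q$ in Theorem A. Suppose $M$ is not injective. Choose a nonzero finite projection $e$ orthogonal to the largest injective direct summand of $M$. Then $eMe$ has no nonzero injective direct summand, and in particular it is of type II$_1$.

By Theorem A, a nonzero direct summand of $eMe$, or its opposite, embeds into a finite-trace corner of the injective algebra $\widehat N\bar\otimes B(\ell_2)$. Its image is the range of a conditional expectation, so it is injective. This is a contradiction.

(2) Necessity follows from the proof of (1) and Connes' uniqueness theorem [C]. For sufficiency, let $p<q<2$. The operator $x\otimes t^{-1/q}$, affiliated with $\mathcal R\bar\otimes L_\infty(0,\infty)$, has singular value function $t^{-1/q}\|x\|_q$. This embeds $L_q(\mathcal R)$ into $(L_p+L_2)(\mathcal R\bar\otimes B(\ell_2))$. The latter space embeds into $L_p(\mathcal R)$ by the Kruglov operator construction of [JSZ, §5].

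(3) If $M\subset\mathcal R^\omega$, then $L_p(M)$ embeds isometrically into a Banach ultrapower of $L_p(\mathcal R)$. Hence it is finitely representable in $S_p$.

Conversely, uniformly bounded distortion gives $L_p(M)\hookrightarrow(S_p)_{\mathcal U}$. By Raynaud's theorem [R], this ultrapower is $L_p(B)$ for a von Neumann algebra $B$ generated by the C$^*$-ultrapower of $B(\ell_2)$. So $B$ is QWEP. This property passes to the core, to amplifications, to corners, and to ranges of conditional expectations [O1, §4]. By Theorem A, $M$ or $M^{op}$ is QWEP. Kirchberg's theorem [K] then shows that $M$ embeds into $\mathcal R^\omega$.

(4) Popa and Vaes [PV, Corollary B] construct group measure space II$_1$ factors $M_a$, $0<a\le1/2$, with $M_a\prec M_b$ only if $a=b$. Group measure space factors are isomorphic to their opposites, so Theorem A applies.

(5) Suppose such an $N$ exists. Let $B=\widehat N\bar\otimes B(\ell_2)$, and choose finite-trace projections $e_k\uparrow1$ in $B$. Let $P$ be a II$_1$ factor with separable predual that contains the direct sum of all the algebras $e_kBe_k$ and their opposites.

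For every nonzero finite-trace projection $f\in B$, there are $k$ and a central projection $z$ with $0\ne zf\precsim e_k$. Otherwise the comparison theorem would show that the central support of $f$ has trace at most $\tau(f)$, which is impossible in $B$.

By Theorem A, every II$_1$ factor with separable predual therefore embeds into a corner of $P$, and so into a corner of $P\bar\otimes\mathcal R$. All nonzero corners of $P\bar\otimes\mathcal R$ are isomorphic to it. This contradicts Ozawa's theorem that there is no separable universal II$_1$ factor [O2].

(6) By [PV, Theorem D], there is a non-hyperfinite group measure space II$_1$ factor $M$ such that every embedding $M\to M^t$ is unitarily conjugate to $x\mapsto1\otimes x\in M_d(\mathbb C)\otimes M$ for some integer $d$.

If $L_p(N)\simeq L_p(M)$, then Theorem A and $M\cong M^{op}$ give $M\prec N\prec M$. Thus
$$1\otimes M\subset N^t\subset M_d(\mathbb C)\otimes M$$
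for some $t$ and $d$. By the splitting theorem of Ge and Kadison [GK], $N^t=D\otimes M$ for a subfactor $D\subset M_d(\mathbb C)$. So $N$ is an amplification of $M$. ∎
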